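\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A sharp form of Marstrand's density theorem\\ for general gauge functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A gauge $h$ is an exact density function in $\RR^d$ if $\mu(B(x,r))/h(r)$ has a positive finite limit $\mu$-almost everywhere for some non-zero measure $\mu$. Marstrand proved that $r^s$ has this property only for integer $s$, and Preiss classified the density functions that vary regularly. Without regular variation, it has been an open question whether $\log h(r)/\log r$ must tend to an integer.

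We show that the answer is negative exactly when $d\geq 3$, and that the possible limits then form the set $[0,d-1]\cup\{d\}$. We also determine, up to bounded factors, all reverse doubling gauges that are density functions in some Euclidean space. The main step is a dimension reduction argument, which shows that a uniformly distributed measure in $\RR^d$ changes its dimension a bounded number of times across all scales.
\end{abstract}

\section{Introduction}

We study the functions that can describe the measure of small balls exactly. By a gauge we mean a non-decreasing function $h:(0,\infty)\to(0,\infty)$; only its behavior near $0$ matters. Following Preiss \cite{P}, we call $h$ an (exact) \emph{density function} in $\RR^d$ if there is a non-zero Radon measure $\mu$ on $\RR^d$ such that
\begin{equation}\label{density}
0<\lim_{r\to0}\frac{\mu(B(x,r))}{h(r)}<\infty\quad\mbox{for $\mu$-a.e. }x.
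\end{equation}
The first obstruction was found by Marstrand.

\begin{theorem}[\cite{Mar}]
If $r^s$ is a density function in $\RR^d$, then $s$ is an integer.
\end{theorem}

Mattila \cite{M1} studied general gauges on the line. Preiss \cite[Section 6]{P} classified the density functions that are \emph{regular}, meaning that $\lim_{r\to0}h(ur)/h(r)$ exists for every $u>0$. This limit must be $u^m$ for an integer $m$. His criterion shows, for instance, that $r/|\log r|$ is a density function and that $r|\log r|$ is not (see also \cite{M3}).

This paper is motivated by the problem of what happens without regularity. The expected extension of Marstrand's theorem is that
\begin{equation}\label{conj}
\lim_{r\to0}\frac{\log h(r)}{\log r}\ \mbox{ exists and is an integer}
\end{equation}
for every density function. To our knowledge this question is due to Preiss; see the open problems in \cite[Chapter 10]{Del}.\footnote{This attribution, and the pointers to \cite[Section 6]{P} and \cite[Chapter 10]{Del}, are given from memory. No proof below depends on them.} We answer it in every dimension.

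\begin{theorem}\label{exponents}
If $d\leq2$, every density function in $\RR^d$ satisfies \eqref{conj}. If $d\geq3$, the limit in \eqref{conj} need not exist, and the set of its possible values is exactly
$$[0,d-1]\cup\{d\}.$$
\end{theorem}

We claim no priority for the case $d\leq 2$, which may be contained in \cite{M1} and \cite{P}. It is proved here for completeness.

Our main result identifies what takes the place of \eqref{conj}. The \emph{profile} of a gauge $h$ is the non-decreasing function
$$L_h(t)=-\log_2h(2^{-t}).$$
A \emph{$K$-broken line} on an interval is a continuous piecewise affine function with at most $K$ pieces, all of whose slopes lie in $\{0,1,\dots,K\}$. Two gauges are \emph{comparable} if their ratio is bounded above and below near $0$. A gauge is \emph{reverse doubling} if $h(r/C)\leq h(r)/2$ for some $C>1$ and all small $r$.

\begin{theorem}\label{main}
For a reverse doubling gauge $h$ the following are equivalent.
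\begin{enumerate}
\item[(i)] $h$ is comparable to a density function in some $\RR^d$.
\item[(ii)] There is $K$ with the following property. For every $T>0$ and all $t\geq t_0(T)$, the profile $L_h$ differs on $[t,t+T]$ by at most $K$ from some $K$-broken line.
\item[(iii)] There are a non-zero Radon measure $\mu$ on some $\RR^d$ and a gauge $\tilde h$ comparable to $h$ such that $\mu(B(x,r))/\tilde h(r)\to1$ as $r\to0$, uniformly for $x\in\supp\mu$.
\end{enumerate}
The implication (i)$\Rightarrow$(ii) holds for all gauges.
\end{theorem}

Thus $r|\log r|$, although not a density function, is comparable to one. For non-integer $s$, no gauge comparable to $r^s$ is a density function. The theorem does not describe density functions more finely than up to bounded factors. Reverse doubling cannot be dropped from (ii)$\Rightarrow$(i); see Remark \ref{slow}.

We now outline the proofs. The blow-ups of a measure satisfying \eqref{density} are uniformly distributed: all balls of radius $r$ centered on the support have the same measure $f(r)$. Preiss \cite[3.11]{P} showed that such an $f$ is asymptotic to a multiple of an integer power of $r$, both at $0$ and at $\infty$. This says nothing about the scales in between. In Section 3 we control all scales at once.

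\begin{theorem}\label{structure}
There is $K=K(d)$ such that, for every uniformly distributed measure in $\RR^d$ with distribution function $f$, the profile $L_f$ differs on all of $\RR$ by at most $K$ from a $K$-broken line with slopes in $\{0,\dots,d\}$.
\end{theorem}

The strategy comes from Nimer's bound \cite{N1} on the singular set of an $n$-uniform measure, which was extended in \cite{N2} to measures whose doubling ratios converge. Building on the connectedness argument of \cite{P}, Nimer blows up along moving centers at the intermediate scale where flatness is lost, and uses the rigidity of the limit to run a dimension reduction. We apply this scheme to bad scales instead of bad points. Each intermediate blow-up lowers either the dimension of the measure or the dimension of a smooth manifold containing its support.

Using Gaussian integrals to confine a support to a level set goes back to \cite{P}, \cite{KoP} and \cite{KiP}. Quantitative versions appear in \cite{DKT} and \cite{Pi}. The statement of Theorem \ref{structure} resembles Tao's theorem \cite{T} on sets of polynomial growth in groups, but here there is no group.

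In Section 4 we prove Theorem \ref{main}. The measures in (iii) are products of Cantor measures built from regular polygons. As in the examples of \cite{P}, they follow different models at widely separated scales. In Section 5 we prove Theorem \ref{exponents}, using an analogue of Nimer's connectedness lemma.

\section{Preliminaries}

Balls are closed. We write $T_{x,r}[\mu](A)=\mu(x+rA)$, and $\rightharpoonup$ denotes weak convergence of Radon measures. Standard facts on weak convergence and differentiation of measures can be found in \cite{M2}.

\subsection{Uniformly distributed measures}

\begin{definition}
A non-zero Radon measure $\nu$ on $\RR^d$ is uniformly distributed, with distribution function $f$, if $\nu(B(x,r))=f(r)$ for all $x\in\supp\nu$ and $r>0$. For such $x$ and $r$ we put $\nu_{x,r}=T_{x,r}[\nu]/f(r)$.
\end{definition}

The following theorem is the only non-elementary result that we use.

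\begin{theorem}[\cite{KiP}]\label{KP}
Let $\nu$ be uniformly distributed in $\RR^d$.
\begin{enumerate}
\item For all $x\in\RR^d$ and $0<s<r$,
\begin{equation}\label{growth}
\nu(B(x,r))\leq5^d(r/s)^df(s).
\end{equation}
\item The support of $\nu$ is a real analytic variety. There are $m\in\{0,\dots,d\}$ and $c>0$ such that $\nu=c\HH^m\res\supp\nu$. Near $\nu$-almost every point, $\supp\nu$ is an $m$-dimensional analytic submanifold.
\end{enumerate}
\end{theorem}

We call these manifold points \emph{regular}. They are dense in $\supp\nu$. At a regular point $x$, the measures $\nu_{x,r}$ converge as $r\to0$ to a multiple of $\HH^m$ on the tangent plane. Moreover $f(r)/r^m$ has a positive finite limit at $0$. We call $m$ the \emph{dimension} of $\nu$, or of $f$.

An analytic variety that contains an open piece of a plane contains the whole plane. This gives the following.

\begin{corollary}\label{proper}
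If $\supp\nu$ is a proper subset of an $m$-plane, then $\dim\nu<m$. If $\dim\nu=d$, then $\nu$ is a multiple of Lebesgue measure.
\end{corollary}

\subsection{Weak convergence and limit gauges}

\begin{definition}
Let $\lambda_j$ be Radon measures on $\RR^d$ with $0\in\supp\lambda_j$, and let $g_j$ be gauges. The sequence $(\lambda_j,g_j)$ is almost uniform if $\inf_jg_j(2)>0$ and, for every $R$, we have $\sup_jg_j(R)<\infty$ and
$$\sup\big\{|\lambda_j(B(x,r))-g_j(r)|:\ x\in\supp\lambda_j\cap B(0,R),\ 0<r\leq R\big\}\to0.$$
\end{definition}

By \eqref{growth}, uniformly distributed measures $\nu_j$ with $0\in\supp\nu_j$ and $f_j(1)=1$ form an almost uniform sequence, with $g_j=f_j$.

\begin{lemma}\label{compact}
Along a subsequence, an almost uniform sequence converges weakly to a uniformly distributed measure $\lambda$. The $g_j$ converge to the distribution function of $\lambda$ at its points of continuity, and the supports converge locally in the Hausdorff sense.
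\end{lemma}

\begin{proof}
We may assume that $\lambda_j\rightharpoonup\lambda$ and, by Helly's theorem, that $g_j\to g$ pointwise. Suppose that points $x_j\in\supp\lambda_j$ converge to $x$ along a subsequence. Comparing balls centered at $x$ and at $x_j$ gives
$$g(r-\epsilon)\leq\lambda(B(x,r))\leq g(r+\epsilon)\qquad(0<\epsilon<r).$$
Taking $x=0$ shows that $\lambda\neq0$. Every point of $\supp\lambda$ is a limit of points of $\supp\lambda_j$. Hence $\lambda$ is uniformly distributed and $g>0$ everywhere. The same inequality then shows that every limit $x$ as above lies in $\supp\lambda$.
\end{proof}

\begin{lemma}\label{blowup}
Let $h$ be a density function in $\RR^d$. Then $h(2r)\leq Ch(r)$ for $r\leq1$. For every sequence $r_j\to0$ there are measures $\lambda_j$ on $\RR^d$ that form an almost uniform sequence with
$$g_j(u)=h(ur_j)/h(r_j).$$
\end{lemma}

\begin{proof}
Let $\theta(x)$ be the limit in \eqref{density}. By the theorems of Egorov and Lusin there is a compact set $E$ with $\mu(E)>0$ on which the convergence is uniform and $\theta$ is positive and continuous. (Suprema over $r$ may be taken over the rationals and the jumps of $h$, so they are measurable.) Choose $x_0\in E$ with $\mu(B(x_0,r)\setminus E)=o(\mu(B(x_0,r)))$.

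The set $E\cap B(x_0,2r)$ is covered by at most $5^d$ balls of radius $r$ centered in $E$. This gives the doubling inequality. Uniformly for $x\in E\cap B(x_0,Rr_j)$ and $u\leq R$, we have
$$\mu(E\cap B(x,ur_j))=\theta(x_0)h(ur_j)+o(h(2Rr_j)).$$
So we can take $\lambda_j=T_{x_0,r_j}[\mu\res E]/(\theta(x_0)h(r_j))$.
\end{proof}

A distribution function obtained from $h$ by Lemmas \ref{blowup} and \ref{compact} will be called a \emph{limit gauge} of $h$. We say that it is taken along $t_j$ if $r_j=2^{-t_j}$.

\section{The exact case: dimension reduction for uniformly distributed measures}

Let $\nu$ be uniformly distributed in $\RR^d$, with support $\Sigma$. In this section, constants depend only on $d$ and on the order of the derivatives involved. The integral
$$G(r)=\int e^{-|y-x|^2/2r^2}\,d\nu(y)$$
is the same for all $x\in\Sigma$. Define, for $z\in\RR^d$,
$$U_r(z)=\frac1{G(r)}\int e^{-|y-z|^2/2r^2}\,d\nu(y),\qquad D(r)=\frac{rG'(r)}{G(r)}.$$
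Then $U_r=1$ on $\Sigma$ and, for $x\in\Sigma$,
\begin{equation}\label{moment}
D(r)=\frac1{G(r)}\int\frac{|y-x|^2}{r^2}\,e^{-|y-x|^2/2r^2}\,d\nu(y).
\end{equation}
Summing \eqref{growth} over annuli gives
\begin{equation}\label{bounds}
C^{-1}f\leq G\leq Cf,\qquad|\nabla^kU_r|\leq C_kr^{-k},\qquad0\leq D\leq C,\qquad|rD'(r)|\leq C.
\end{equation}
We think of $D(r)$ as the dimension of $\nu$ at scale $r$, and we set
$$I(\nu,R)=\int_0^R\dist\big(D(r),\{0,\dots,d\}\big)\,\frac{dr}r.$$
Note that $I(\nu_{x,r},1)=I(\nu,r)$ for \emph{every} $x\in\Sigma$. This is what allows us to move the center of a blow-up freely. Our goal is the following estimate.

\begin{theorem}\label{dini}
There is $C(d)$ such that $I(\nu,\infty)\leq C(d)$ for every uniformly distributed measure $\nu$ in $\RR^d$.
\end{theorem}

We first show that $D(r)$ is close to an integer wherever the support is close to a plane.

\begin{lemma}\label{flat}
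Let $0\in\Sigma$, let $P$ be a linear $m$-plane, and let $\Lambda\geq1$ and $\beta>0$. Suppose that $\Sigma\cap B(0,\Lambda r)$ lies within distance $\beta r$ of $P$, and that $P\cap B(0,r)$ lies within distance $\beta r$ of $\Sigma$. Then
$$|D(r)-m|\leq C(\beta^{1/2}+\Lambda^{-1}).$$
\end{lemma}

\begin{proof}
We may assume that $r=1$ and, since $D$ is bounded, that $\beta\leq1$. Let $p$ be the probability measure $G(1)^{-1}e^{-|y|^2/2}\nu$. Then
$$\int\dist(y,P)^2\,dp\leq\beta^2+\Lambda^{-1}\int|y|^3\,dp\leq\beta^2+C\Lambda^{-1}.$$
Let $e\in P$ be a unit vector. Since $U_1=1$ on $\Sigma$, we have $|U_1(te)-1|\leq C\beta$ for $|t|\leq1$. A second difference with step $t=\beta^{1/4}$ gives
$$\Big|\int\langle y,e\rangle^2\,dp-1\Big|=|\partial_e^2U_1(0)|\leq C\beta t^{-2}+Ct^2\leq C\beta^{1/2}.$$
Now sum over an orthonormal basis of $P$ and use \eqref{moment}.
\end{proof}

\begin{definition}
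A sequence of uniformly distributed measures $\nu_j$, with supports $\Sigma_j\ni0$ and $f_j(1)=1$, is bad if $I(\nu_j,1)\to\infty$. It has type $(n,m)$, where $m\leq n\leq d$ and $\RR^m\subset\RR^n\subset\RR^d$ are the coordinate planes, if in addition:
\begin{itemize}
\item $\nu_j$ converges weakly to a positive multiple of $\HH^m\res\RR^m$;
\item $\Sigma_j\cap B(0,4)$ lies in the graph of a map $\varphi_j:B^n(0,4)\to\RR^{d-n}$, and $\varphi_j\to0$ in $C^\infty$.
\end{itemize}
\end{definition}

\begin{lemma}\label{recenter}
Let $\nu_j\rightharpoonup\nu$ be a bad sequence. Suppose that, in a fixed neighborhood of $0$, the supports $\Sigma_j$ lie in $n$-dimensional graphs $M_j$ that converge in $C^\infty$ to a graph $M$. Then there is a bad sequence of type $(n,\dim\nu)$.
\end{lemma}

\begin{proof}
Take a regular point $x$ of $\nu$ close to $0$, and points $x_j\in\Sigma_j$ with $x_j\to x$. The tangent plane $V$ of $\supp\nu$ at $x$ lies in $T_xM$. For all but countably many $r$ we have $(\nu_j)_{x_j,r}\rightharpoonup\nu_{x,r}$. Choose $r_j\to0$ so slowly that $(\nu_j)_{x_j,r_j}$ converges to a multiple of Hausdorff measure on $V$, and that
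$$I(\nu_j,r_j)\geq I(\nu_j,1)-C\log(1/r_j)\to\infty.$$
The manifolds $(M_j-x_j)/r_j$ converge to $T_xM$ in $C^\infty$ on bounded sets. After a rotation, $(\nu_j)_{x_j,r_j}$ is the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dini}]
If the theorem fails, translation and rescaling produce a bad sequence. By Lemma \ref{compact}, and Lemma \ref{recenter} with $n=d$, there is a bad sequence of some type $(n,m)$. Choose one with $n$ minimal and, for this $n$, with $m$ minimal. We will compare $\Sigma_j$ with a smooth $m$-manifold and blow up at the scale where the two separate.

\medskip
\emph{Step 1: the separation scale.} Write points of $\RR^n$ as $z=(p,q)\in\RR^m\times\RR^{n-m}$, and let $\Phi_j(z)=(z,\varphi_j(z))$. Let $w_j=U_1\circ\Phi_j$, where $U_1$ is the function associated with $\nu_j$. Then $w_j(z)=1$ whenever $\Phi_j(z)\in\Sigma_j$. By weak convergence, \eqref{growth} and \eqref{bounds},
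\begin{equation}\label{wlimit}
w_j(p,q)\to e^{-|q|^2/2}\quad\mbox{in }C^\infty(B^n(0,4)).
\end{equation}
For large $j$, the implicit function theorem gives maps $\gamma_j:B^m(0,3)\to\RR^{n-m}$ with
$$\nabla_qw_j(p,\gamma_j(p))=0,\qquad\gamma_j\to0\mbox{ in }C^\infty.$$
The set $Z_j=\{z\in B^n(0,3):\Phi_j(z)\in\Sigma_j\}$ is compact and contains $0$. Define
$$\rho_j=\max_{(p,q)\in Z_j}|q-\gamma_j(p)|,\qquad\eta_j=\max_{|p|\leq1}\dist\big((p,\gamma_j(p)),Z_j\big),$$
and $\tau_j=\max(\rho_j,\eta_j)$. Since the supports converge, $\tau_j\to0$.

\medskip
\emph{Step 2: the scales above $\tau_j$.} Let $\Psi_j(p)=\Phi_j(p,\gamma_j(p))$, and let $P_j$ be the image of $d\Psi_j(0)$. Since $\Phi_j(0)=0$ and $|\gamma_j(0)|\leq\tau_j$, we have
$$|\Psi_j(p)-d\Psi_j(0)p|\leq C(\tau_j+|p|^2).$$
So for $s\leq1$, the set $\Sigma_j\cap B(0,s)$ lies within $C(\tau_j+s^2)$ of $P_j$, and $P_j\cap B(0,s)$ lies within the same distance of $\Sigma_j$.

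For $\tau_j<r\leq1$, apply Lemma \ref{flat} with $\Lambda=r^{-1/4}$ and $\beta=C(\tau_j/r+r^{1/2})$. We get
$$|D_j(r)-m|\leq C\big((\tau_j/r)^{1/2}+r^{1/4}\big),\quad\mbox{hence}\quad\int_{\tau_j}^1|D_j(r)-m|\,\frac{dr}r\leq C.$$
Therefore $\tau_j>0$ for large $j$, and $I(\nu_j,\tau_j)\to\infty$. In other words, $(\nu_j)_{x_j,\tau_j}$ is bad for every choice of $x_j\in\Sigma_j$. After passing to a subsequence, we are in one of the following two cases.

\medskip
\emph{Step 3: the case $\rho_j/\tau_j\to0$.} Here $\eta_j=\tau_j$. Choose $p_j$ with $|p_j|\leq1$ attaining $\eta_j$, and a point $z_j\in Z_j$ nearest to $(p_j,\gamma_j(p_j))$. Let $x_j=\Phi_j(z_j)$. We may assume that
$$(\nu_j)_{x_j,\tau_j}\rightharpoonup\nu,\qquad\frac{(p_j,\gamma_j(p_j))-z_j}{\tau_j}\to e.$$
Since $\rho_j=o(\tau_j)$ and the gradients of $\gamma_j$ and $\varphi_j$ tend to $0$, both $\supp\nu$ and $e$ lie in $\RR^m$. By the choice of $z_j$, we have $\dist(e,\supp\nu)\geq1$. Corollary \ref{proper} gives $\dim\nu<m$.

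The rescaled graphs of the $\varphi_j$ converge smoothly to $\RR^n$. So Lemma \ref{recenter} yields a bad sequence of type $(n,\dim\nu)$, which contradicts the minimality of $m$.

\medskip
\emph{Step 4: the case $\rho_j\geq c\tau_j$ for some $c>0$.} Choose $z_j=(p_j,q_j)\in Z_j$ attaining $\rho_j$, and let $x_j=\Phi_j(z_j)$. By \eqref{wlimit},
$$\nabla_qw_j(z_j)=-(q_j-\gamma_j(p_j))+o(\rho_j),$$
so $|\nabla w_j(z_j)|\geq c\tau_j/2$ for large $j$. For $|z|\leq1$, put
$$v_j(z)=\frac{w_j(z_j+\tau_jz)-1}{\tau_j|\nabla w_j(z_j)|}.$$
Then $v_j(0)=0$ and $|\nabla v_j(0)|=1$, and the derivatives of each order $k\geq2$ are bounded uniformly in $j$. A subsequence of the $v_j$ converges in $C^\infty$. Near $0$, their zero sets are therefore smoothly converging hypersurfaces of $\RR^n$.

Lift these hypersurfaces to the rescaled graphs of the $\varphi_j$. We obtain smoothly converging $(n-1)$-dimensional graphs that contain the supports of $(\nu_j)_{x_j,\tau_j}$ near $0$. Lemmas \ref{compact} and \ref{recenter} now contradict the minimality of $n$.
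\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $u(t)=D(2^{-t})=L_G'(t)$ and $\delta(t)=\dist(u(t),\{0,\dots,d\})$. By \eqref{bounds}, $u$ is bounded and Lipschitz. By Theorem \ref{dini}, $\int_\RR\delta\leq C$. In particular $\delta(t)\to0$ as $t\to-\infty$.

Given $t$, let $t'\leq t$ be the largest number with $\delta(t')\leq1/4$, and let $m(t)$ be the integer nearest to $u(t')$. Each jump of $m$ is the right endpoint of an interval of length at least $1/C$ on which $\delta>1/4$. These intervals are disjoint, so $m$ has at most $C$ jumps. Moreover $|u-m|\leq C\delta$ everywhere. Hence $L_G$ is within $C$ of a primitive of $m$. By \eqref{bounds}, so is $L_f$.
\end{proof}

\section{The general case: density functions up to constants}

We first describe the building blocks of our examples.

\begin{definition}
A set $A\subset[0,\infty)$ is admissible, with associated measure $\sigma_A$, in the following two cases.
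\begin{itemize}
\item $A=[0,\infty)$. Then $\sigma_A$ is Lebesgue measure on $\RR$.
\item $A=\bigcup_{k\geq1}[a_k,b_k)$ for integers $a_1<b_1<a_2<\cdots$, and the gaps $a_{k+1}-b_k$ are at least $4$ and tend to $\infty$. Then $\sigma_A$ is the law in $\mathbb{C}=\RR^2$ of $\sum_k2^{-a_k}\zeta_k$, where the $\zeta_k$ are independent and $\zeta_k$ is uniform among the $N_k$-th roots of unity, $N_k=2^{b_k-a_k}$.
\end{itemize}
\end{definition}

At scale $2^{-t}$, the measure $\sigma_A$ looks one-dimensional if $t\in A$, and zero-dimensional otherwise. The passage from a line to separate dots makes the measure of balls jump. In a product, these jumps can be smoothed out by another factor.

\begin{proposition}\label{product}
Let $A_1,\dots,A_q$ be admissible. Assume that every sequence $t_j\to\infty$ has a subsequence along which
\begin{equation}\label{long}
[t_j+\kappa,\,t_j+T_j]\subset A_i\quad\mbox{for some fixed $i$ and $\kappa\geq0$, and some }T_j\to\infty.
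\end{equation}
Let $\mu=\sigma_{A_1}\times\dots\times\sigma_{A_q}$. Then there is a gauge $\tilde h$ such that $\mu(B(x,r))/\tilde h(r)\to1$ uniformly on $\supp\mu$, and
$$L_{\tilde h}(t)=\sum_i|A_i\cap[0,t]|+O(1)\quad\mbox{as }t\to\infty.$$
\end{proposition}

\begin{proof}
Let $r=2^{-t}$ be small. We replace each factor by a model $\pi_i$ that depends on $r$. A Lebesgue factor is its own model.

For a factor of the second kind, choose $k$ with
\begin{equation}\label{active}
\tfrac12(b_{k-1}+a_k)\leq t<\tfrac12(b_k+a_{k+1}).
\end{equation}
Let $\pi_i$ be the law of $2^{-a_k}\zeta_k$, multiplied by $(N_1\cdots N_{k-1})^{-1}$. Distinct values of the $l$-th term of the series are at least $4\cdot2^{-b_l}$ apart. The later terms have total modulus at most $2\cdot2^{-a_{l+1}}$. Hence two points of the support at distance at most $r$ have the same first $k-1$ terms. The terms after the $k$-th contribute $o(r)$, by \eqref{active} and because the gaps tend to $\infty$.

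Each $\pi_i$ is uniformly distributed. Counting vertices shows that its balls of radius $r$ have measure comparable to $2^{-|A_i\cap[0,t]|}$. The product of the $\pi_i$ is uniformly distributed too; let $g_r$ be its distribution function. There is $\epsilon=\epsilon(r)\to0$ such that
\begin{equation}\label{sandwich}
g_r((1-\epsilon)r)\leq\mu(B(x,r))\leq g_r((1+\epsilon)r)\quad\mbox{for all }x\in\supp\mu.
\end{equation}
By \eqref{growth}, both bounds are comparable to $\prod_i2^{-|A_i\cap[0,t]|}$. If we show that their difference is $o(g_r(r))$, we can take $\tilde h(r)=\mu(B(x_0,r))$ for any $x_0\in\supp\mu$.

It suffices to argue along a sequence $r=2^{-t_j}$ satisfying \eqref{long}. By Fubini's theorem and \eqref{growth}, it is enough to prove that, for the index $i$ in \eqref{long},
\begin{equation}\label{shell}
\frac{\pi_i(\{y:|y-z|^2\in J\})}{\pi_i(B(z,r))}\to0,
\end{equation}
uniformly for $z\in\supp\pi_i$ and intervals $J$ of length $4\epsilon r^2$.

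For a Lebesgue factor this ratio is at most $2\sqrt\epsilon$. For the other kind, the interval $[a_k,b_k)$ containing $[t_j+\kappa,t_j+T_j]$ is, for large $j$, the one selected by \eqref{active}. So $\pi_i$ is carried by a regular $N$-gon of radius $R$, where
$$N\to\infty,\qquad R\geq2^{-\kappa}r,\qquad R/N\leq2^{-T_j}r.$$
Squared chords of this polygon have the form $2R^2(1-\cos\theta)$, and $\arccos$ is $\frac12$-H\"older. Hence the proportion of vertices counted in the numerator of \eqref{shell} is at most $C(1/N+\sqrt\epsilon\,r/R)$. The proportion counted in the denominator is at least $c\min(1,r/R)$. So the ratio is at most
$$C\Big(\frac1N+\frac R{Nr}+\sqrt\epsilon\,\Big(1+\frac rR\Big)\Big),$$
which tends to $0$.
\end{proof}

We are now in a position to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (iii) implies (i).

\medskip
(i)$\Rightarrow$(ii). Condition (ii) is invariant under comparability, so let $h$ be a density function in $\RR^d$. Fix $T$ and a sequence $t_j\to\infty$. Passing to a subsequence, let $f$ be a limit gauge along $t_j$. By monotonicity, for large $j$ we have
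$$\tfrac12f(u/4)\leq\frac{h(u2^{-t_j})}{h(2^{-t_j})}\leq2f(4u)\quad\mbox{for all }u\in[2^{-T},1].$$
By \eqref{growth}, $L_h(t_j+\cdot)-L_h(t_j)$ is within $C(d)$ of $L_f$ on $[0,T]$. Since the sequence was arbitrary, Theorem \ref{structure} gives (ii), with $K$ depending only on $d$.

\medskip
(ii)$\Rightarrow$(iii). Write $L=L_h$. We first patch the broken lines together. Choose positive integers $s_1<s_2<\cdots$ with $s_{j+1}-s_j\to\infty$, such that $L$ is within $K$ of a $K$-broken line $\psi_j$ on $[s_j,s_{j+1}]$. For integers $l\in[s_j,s_{j+1})$, let $m$ be equal on $[l,l+1)$ to the right derivative of $\psi_j$ at $l$. Put $m=0$ on $[0,s_1)$. Then
$$\int_{s_j}^tm=L(t)-L(s_j)+O(K^2)\quad\mbox{for }t\in[s_j,s_{j+1}].$$
In particular, the integer $\int_{s_j}^{s_{j+1}}m$ differs by $O(K^2)$ from the non-negative integer $\lfloor L(s_{j+1})\rfloor-\lfloor L(s_j)\rfloor$. We make the two equal in $O(K^2)$ moves. Each move raises $m$ by $1$ on an interval $[l,l+1)$, or lowers it by $1$ on such an interval where it is positive.

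The result is a bounded step function $m$ with values in the non-negative integers, and
\begin{equation}\label{primitive}
\int_0^tm=L(t)+O(1).
\end{equation}
There is also an integer $K_1\geq1$ with the following property: for every $T$, each interval of length $T$ far enough to the right contains at most $K_1$ jumps of $m$.

Next we split $m$ into admissible sets. For $1\leq l\leq\max m$, consider the maximal intervals of $\{m\geq l\}$. If there are finitely many, this set differs by a bounded set from $\emptyset$ or from $[0,\infty)$. If there are infinitely many, distribute them cyclically among $K_1+1$ families. More than $K_1$ jumps lie between consecutive members of a family, so the gaps in each family tend to $\infty$. After discarding finitely many intervals, we obtain admissible sets $A_1,\dots,A_q$ with $m=\sum_i\chi_{A_i}$ outside a bounded set.

It remains to check \eqref{long}. Let $t_j\to\infty$. The distance from $t_j$ to the $(K_1+1)$-th jump of $m$ after $t_j$ tends to $\infty$ (we take it to be infinite if there is no such jump). So along a subsequence, $m$ is constant on $[t_j+\kappa,t_j+T_j]$ for some $\kappa$ and some $T_j\to\infty$. By reverse doubling and \eqref{primitive}, this constant is positive for large $j$. The interval then lies in one maximal interval of $\{m\geq1\}$, hence in one of the $A_i$. Proposition \ref{product} and \eqref{primitive} give (iii).
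\end{proof}

\section{The case of a fixed space: exponents of density functions}

In this section we prove Theorem \ref{exponents}. Note that $\log h(r)/\log r=L_h(t)/t$ when $r=2^{-t}$.

\subsection{Connectedness of limit gauges}

For a gauge $g$, define
$$F_g(t)=\int_t^{t+1}\big(L_g(\tau+1)-L_g(\tau)\big)\,d\tau.$$
Let $h$ be a density function. By doubling, $F_h$ is bounded and Lipschitz on $[0,\infty)$, and $\int_0^tF_h=L_h(t)+O(1)$. If $f$ is a limit gauge along $t_j$, then
\begin{equation}\label{Flimits}
F_h(t_j+\cdot)\to F_f\mbox{ locally uniformly},\qquad\lim_{t\to\infty}F_f(t)=\dim f.
\end{equation}
The next lemma follows the stopping argument in the connectedness lemma of \cite{N1}, with the direction of the scales reversed.

\begin{lemma}\label{connected}
Suppose that a multiple of $u^m$ is a limit gauge of $h$. Then either $F_h(t)\to m$ as $t\to\infty$, or $h$ has a limit gauge of dimension $m$ that is not a multiple of $u^m$.
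\end{lemma}

\begin{proof}
There are $t_j\to\infty$ with $F_h(t_j+\cdot)\to m$ locally uniformly. Suppose that $F_h\not\to m$. Then, for some $\kappa\in(0,1)$, we have $|F_h-m|>\kappa$ at arbitrarily large times. Let $s_j$ be the last time before $t_j$ at which $|F_h-m|=\kappa$. Then $s_j\to\infty$ and $t_j-s_j\to\infty$.

A limit gauge $f$ along a subsequence of $s_j$ satisfies $|F_f-m|\leq\kappa$ on $[0,\infty)$, so $\dim f=m$. It also satisfies $|F_f(0)-m|=\kappa$, so it is not a multiple of $u^m$.
\end{proof}

\begin{lemma}\label{average}
If the dimensions of all limit gauges of $h$ lie in $[m_1,m_2]$, then so do all limit points of $L_h(t)/t$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. We claim that there is $T$ such that every large $t$ admits an integer $l\in[1,T]$ with $\int_t^{t+l}F_h\leq(m_2+\epsilon)l$. Otherwise some limit gauge $f$ would satisfy $\int_0^lF_f\geq(m_2+\epsilon)l$ for all $l$, contrary to \eqref{Flimits}. Placing such intervals end to end gives $\limsup L_h(t)/t\leq m_2+\epsilon$. The lower bound is proved in the same way.
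\end{proof}

\begin{corollary}\label{gap}
If $h$ is a density function in $\RR^d$, then either $L_h(t)/t\to d$ or $\limsup L_h(t)/t\leq d-1$.
\end{corollary}

\begin{proof}
By Corollary \ref{proper}, every limit gauge of dimension $d$ is a multiple of $u^d$. If there is one, Lemma \ref{connected} gives $F_h\to d$. If there is none, apply Lemma \ref{average}.
\end{proof}

\subsection{Limit gauges of dimension zero}

\begin{proposition}\label{zero}
Let $h$ be a density function in $\RR^d$ with $h(0+)=0$. Then some limit gauge of $h$ has positive dimension. If $d\leq2$, all of them do.
\end{proposition}

\begin{proof}
Suppose not. By Lemma \ref{connected} with $m=0$, and since $\RR\subset\RR^2$, we are in one of two situations:
\begin{enumerate}
\item[(a)] every limit gauge has dimension $0$;
\item[(b)] $d=2$, and some non-constant limit gauge has dimension $0$.
\end{enumerate}
Take $(\lambda_j,g_j)$ from Lemma \ref{blowup}, converging to a limit gauge of dimension $0$, non-constant in case (b). The atoms of the limit must split at smaller and smaller scales. We will show that the splittings run out of directions.

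Fix a non-principal ultrafilter. All limits, all symbols $o$ and $O$, and the phrase ``most $j$'' refer to it. Lemma \ref{compact} holds for such limits with the same proof. A \emph{point} is a bounded sequence $x=(x_j)$ with $x_j\in\supp\lambda_j$. We usually omit the index $j$.

\medskip
\emph{Step 1: clusters.} Put $\rho^0=1$. Given scales $\rho^i=(\rho^i_j)$, let
$$\theta_i=\lim_{u\to0}\lim_jg_j(u\rho^i_j).$$
Thus $\theta_0>0$. Suppose that $\theta_i>0$. Write $x\sim_iy$ if $|x-y|=o(\rho^i)$, and call the equivalence classes \emph{$i$-clusters}. Inequivalent points are centers of disjoint balls of limiting mass at least $\theta_i$. So only finitely many $i$-clusters lie within any given distance of the origin.

Define
$$\rho_j^{i+1}=\inf\{r:g_j(r)\geq\tfrac23\theta_i\}.$$
This is positive because $h(0+)=0$, and $\rho^{i+1}=o(\rho^i)$. If $x\sim_iy$, then $|x-y|\leq4\rho^{i+1}$ for most $j$. Indeed, otherwise a ball of radius $o(\rho^i)$ about $x$ would contain two disjoint balls, each of limiting mass at least $\frac23\theta_i$.

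By Lemma \ref{compact}, $\lim T_{x_j,\rho_j^{i+1}}[\lambda_j]$ is uniformly distributed, with compact support
$$S_i(x)=\{\lim(y-x)/\rho^{i+1}:\ y\sim_ix\}.$$
We have $S_i(x)\neq\{0\}$. Otherwise, for small fixed $u$ and most $j$, all the mass of $B(x,u\rho^i)$ would lie in $B(x,\rho^{i+1}/2)$, which would give $\theta_i\leq\frac23\theta_i$. Also, $S_i(x)$ lies on a sphere, because the second moment of the limit measure about a point of its support does not depend on that point.

If $S_i(x)$ is finite, then $\theta_{i+1}>0$. In case (a) we always have $\theta_{i+1}>0$, since the distribution function of the limit measure is a multiple of a limit gauge.

\medskip
\emph{Step 2: shells.} A \emph{shell} is a triple $(i,x,r)$, where $x$ is a point and $r=(r_j)$ is bounded with $\lim r/\rho^i>0$, such that some point $y$ satisfies
\begin{equation}\label{onshell}
|y-x|=r+o(\rho^i).
\end{equation}
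These points $y$ form finitely many $i$-clusters. Their directions $\lim(y-x)/|y-x|$ form a finite non-empty set $\Delta(i,x,r)$.

Write $\rho=\rho^{i+1}$. Fix a point $y^1$ satisfying \eqref{onshell}, and let $r'=|y^1-x|$. Let $y^1,\dots,y^n$ represent the $i$-clusters on which $|y-x|=r'+O(\rho)$. Let $e_1,\dots,e_n\in\Delta(i,x,r)$ be their directions, and let $c_l=\lim(|y^l-x|-r')/\rho$.

Take $x'\sim_ix$, and let $z=\lim(x'-x)/\rho\in S_i(x)$. Since $r'/\rho\to\infty$, the finite values of $\lim(|y-x'|-r')/\rho$, as $y$ runs over all points, form the compact set
$$R(x')=\bigcup_{l=1}^n\{c_l+\langle w-z,e_l\rangle:\ w\in S_i(y^l)\}.$$
Every ball $B(y,\epsilon\rho)$ about a point $y$ has positive limiting mass. By almost uniformity, $u\in R(x')$ if and only if
$$\lim\big[g_j(r'+(u+\epsilon)\rho)-g_j(r'+(u-\epsilon)\rho)\big]>0\quad\mbox{for all }\epsilon>0.$$
Hence $R(x')$ does not depend on $x'$. Let $\alpha$ be its minimum, and let $\alpha_l$ be the minimum of $c_l+\langle w,e_l\rangle$ over $w\in S_i(y^l)$. Then
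\begin{equation}\label{minimum}
\min_l\big(\alpha_l-\langle z,e_l\rangle\big)=\alpha\quad\mbox{for all }z\in S_i(x).
\end{equation}
In the plane, \eqref{minimum} places $S_i(x)$ in the intersection of a circle with finitely many lines, so $\theta_{i+1}>0$. Thus, in both cases, $(i+1,x',r'+\alpha\rho)$ is a shell. We call it the \emph{successor} at $x'$. Its set of directions is
$$\{e_l:\ \alpha_l-\langle z,e_l\rangle=\alpha\}\subset\Delta(i,x,r).$$
In case (b) there is a shell with $i=0$, because the limit of the $\lambda_j$ is not a single atom. By induction, $\theta_i>0$ for all $i$ in both cases.

Suppose that a direction $e$ belongs to the successors at all $x'\sim_ix$. Then $\min\{\alpha_l:e_l=e\}-\langle z,e\rangle=\alpha$ for all $z\in S_i(x)$. Since $0\in S_i(x)$, this gives
\begin{equation}\label{perp}
S_i(x)\subset e^\perp.
\end{equation}

\emph{Step 3: dimension reduction.} Consider pairs consisting of an $i$-cluster $X$, for some $i$, and a linear subspace $W$ with $S_l(x)\subset W$ for all $x\in X$ and $l\geq i$. Choose such a pair with $\dim W$ minimal.

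Now consider the shells $(k,x,r)$ with $k>i$, $x\in X$ and $r=o(\rho^i)$. They exist because $S_i(x)\neq\{0\}$, and their successors are of the same kind. Their directions lie in $W$. Indeed, a point $y$ on such a shell satisfies $y\sim_lx$ and $y\not\sim_{l+1}x$ for some $l\geq i$, so its direction is that of a non-zero element of $S_l(x)$.

Among these shells choose $(k,x,r)$ with the fewest directions, and let $e\in W$ be one of its directions. All its iterated successors have the same set of directions. By \eqref{perp}, $S_l(x')\subset W\cap e^\perp$ for all $x'\sim_kx$ and $l\geq k$. This contradicts the minimality of $\dim W$.
\end{proof}

\begin{remark}\label{slow}
The gauge $1/|\log r|$ satisfies condition (ii) of Theorem \ref{main}. If a density function were comparable to it, all its limit gauges would be bounded below, hence of dimension $0$. Proposition \ref{zero} excludes this in every $\RR^d$.
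\end{remark}

\subsection{Exponents smaller than one in $\RR^3$}

\begin{proposition}\label{small}
For every $s\in(0,1)$ there is a density function $h$ in $\RR^3$ with $L_h(t)/t\to s$.
\end{proposition}

\begin{proof}
For $k\geq k_0$, with $k_0$ large, let
$$a_k=2^{-k^2},\qquad b_k=2^{-\lfloor2(1-s)k\rfloor}a_k,\qquad n_k=2^{\lfloor\sqrt k\rfloor}.$$
Then $b_k=o(a_k)$, and
\begin{equation}\label{param}
\frac{n_kn_{k+1}a_{k+1}}{b_k}=2^{-2sk+O(\sqrt k)},\qquad\frac{n_ka_kb_{k+1}}{b_k^2}=2^{-2sk+O(\sqrt k)}.
\end{equation}
Generation $k_0$ consists of one unit segment. Given a segment of generation $k$, cut it into pieces of length $a_k$. Around the midpoint of each piece, in the plane normal to the segment, place a regular $n_k$-gon of perimeter $b_k$. We take these polygons to be translates of each other. Their sides are the children of the segment, and belong to generation $k+1$.

Choose a random line of descent $S_{k_0},S_{k_0+1},\dots$, giving all children of a segment the same probability. Let $p_k\in S_k$ be the center of the polygon containing $S_{k+1}$. Then $p_k$ converges to a point $Y$, with $|Y-p_k|\leq2b_k$. Let $\mu$ be the law of $Y$. Each possible history up to the choice of $p_k$ has the same probability $M_k$, and $M_{k+1}=M_ka_{k+1}/b_k$.

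Call a line of descent \emph{good} if every $p_k$ is at distance at least $4n_ka_k$ from the endpoints of $S_k$. Since $S_{k+1}$ has length $b_k/n_k$, the first relation in \eqref{param} shows that good lines have positive probability. Their limits form a compact set $E$ with $\mu(E)>0$.

Fix a good line $(S_k^*,p_k^*)$, with limit $x$. We claim that
\begin{equation}\label{same}
|Y-x|\leq n_ka_k\ \implies\ S_l=S_l^*\mbox{ for all }l\leq k.
\end{equation}
This is clear for $k=k_0$. Assume it for $k$, and let $|Y-x|\leq n_{k+1}a_{k+1}$. Then $S_{k+1}$ is a child of $S_k^*$, and $|p_{k+1}-p_{k+1}^*|<4n_{k+1}a_{k+1}$. The other sides of the polygon containing $S_{k+1}^*$ are no closer to $p_{k+1}^*$ than the nearer endpoint of $S_{k+1}^*$. The other polygons are at distance at least $a_k$. So $S_{k+1}=S_{k+1}^*$, which proves the claim.

Let $\Theta_k(u)=\frac2\pi\arcsin\min(1,\pi u/b_k)$. This is the distribution function of the uniform probability on a circle of length $b_k$. We show that, uniformly for $n_{k+1}a_{k+1}<r\leq n_ka_k$,
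\begin{equation}\label{necklace}
\mu(B(x,r))=(1+o(1))\,M_k\sum_{i\in\mathbb{Z}}\Theta_k\Big(\sqrt{(r^2-i^2a_k^2)_+}\Big).
\end{equation}
By \eqref{same}, only descendants of $S_k^*$ contribute. Index the polygons along $S_k^*$ by $i$, with $i=0$ at $p_k^*$. All indices $|i|\leq2n_k$ occur, and no others contribute.

Given the polygon, $p_{k+1}$ is uniform among $b_k/a_{k+1}$ points, equally spaced in arc length. Parametrize the polygon and the circle by arc length. Since $n_k\to\infty$, corresponding chords have ratio $1+o(1)$. Therefore
$$|Y-x|=\sqrt{i^2a_k^2+(1+o(1))w^2}+O(b_{k+1}),$$
where the circular chord $w$ has distribution function $\Theta_k+O(a_{k+1}/b_k)$.

Suppose first that $r\leq a_k/2$. Then only $i=0$ contributes. We have $b_{k+1}=o(r)$ and $a_{k+1}/b_k=o(\Theta_k(r))$. Also $\Theta_k((1+o(1))r)=(1+o(1))\Theta_k(r)$. This gives \eqref{necklace}.

Suppose now that $r>a_k/2$. The second relation in \eqref{param} gives
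$$|Y-x|^2=i^2a_k^2+w^2+o(b_k^2).$$
The function $v\mapsto\Theta_k(b_k\sqrt{v_+})$ is uniformly continuous and does not depend on $k$. So the $i$-th polygon contributes $M_k$ times the $i$-th term of the sum in \eqref{necklace}, with error $o(M_k)$. There is no error unless $|r^2-i^2a_k^2|\leq b_k^2$, which holds for at most two values of $i$. The sum is at least $1$, so \eqref{necklace} follows.

The main term in \eqref{necklace} does not depend on $x\in E$. Let $h(r)=\mu(B(x_0,r))$ for some $x_0\in E$. By the Besicovitch density theorem, $\mu\res E$ satisfies \eqref{density}, with limit $1$. Finally, $h(a_k)=(1+o(1))M_k=2^{-sk^2+O(k)}$. By monotonicity, $L_h(t)/t\to s$.
\end{proof}

We can now collect the results of this section.

\begin{proof}[Proof of Theorem \ref{exponents}]
Let $h$ be a density function in $\RR^d$. If $h(0+)>0$, then $L_h(t)/t\to0$. If $h(0+)=0$ and $d\leq2$, then Proposition \ref{zero} and Lemma \ref{average} give $\liminf L_h(t)/t\geq1$. Corollary \ref{gap} then yields \eqref{conj}.

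Let $d\geq3$. By Corollary \ref{gap}, the limit, if it exists, lies in $[0,d-1]\cup\{d\}$. Integer values are attained by Hausdorff measure on planes. Values in $(0,1)$ are attained by Proposition \ref{small}.

Now let $s=n+\theta$, where $n\in\{1,\dots,d-2\}$ and $0<\theta<1$. For every admissible set $A$ of the second kind, Proposition \ref{product} applies to the measure $\mathcal{L}^n\times\sigma_A$ on $\RR^{n+2}\subset\RR^d$. Indeed, a Lebesgue factor always satisfies \eqref{long}. We obtain a density function with
\begin{equation}\label{example}
L_h(t)=nt+|A\cap[0,t]|+O(1).
\end{equation}
Taking $a_k=k^2$ and $b_k=a_k+\lfloor\theta a_{k+1}\rfloor-\lfloor\theta a_k\rfloor$, for $k$ large, gives $L_h(t)/t\to s$. Taking $a_k=4^k$ and $b_k=2\cdot4^k$ gives a density function for which $L_h(t)/t$ has no limit.
\end{proof}

\begin{remark}
In the first choice after \eqref{example}, $k^2$ can be replaced by any sequence of integers with $a_{k+1}-a_k\to\infty$, however slowly. Then $|L_h(t)-st|\leq a_{k+1}-a_k+O(1)$ on $[a_k,a_{k+1}]$. So for non-integer $s\in(1,d-1)$ and any function $\omega$ with $\omega(r)\to\infty$ as $r\to0$, there is a density function in $\RR^d$ with
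$$r^s/\omega(r)\leq h(r)\leq r^s\omega(r)\quad\mbox{for small }r.$$
By Theorem \ref{main}, this is impossible for bounded $\omega$. In this range, Marstrand's theorem therefore survives every bounded perturbation of the gauge, and no unbounded bound on the perturbation suffices.
\end{remark}

\end{document}
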